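\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{exttheo}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HHH}{\mathcal{H}}
\newcommand{\MMM}{\mathcal{M}}
\newcommand{\DDD}{\mathcal{D}}
\newcommand{\NNN}{\mathcal{N}}
\newcommand{\PPP}{\mathcal{P}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\ang}{\nabla_{\!\mathrm{ang}}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\indic}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}

\title[Soliton resolution on domains]{Soliton resolution for the energy-critical wave equation outside a star-shaped obstacle and at a boundary}
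\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the focusing quintic wave equation on three-dimensional domains with Dirichlet boundary conditions, without symmetry. Outside a star-shaped obstacle, every global finite energy solution is shown to approach a free wave plus a finite sum of decoupled solitons, outside a set of times of density zero. No a priori bound is assumed. On an arbitrary domain with smooth compact boundary, we obtain the corresponding decomposition for all type II blow-up solutions, including those that blow up on the boundary.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^3$ be a connected open set whose boundary is compact and smooth (possibly empty), and let $K=\R^3\setminus\Omega$. We write $\nu$ for the unit normal on $\partial\Omega$ pointing into $\Omega$.

This article describes large real-valued solutions of the focusing energy-critical wave equation
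\begin{equation}
\label{NLW}
\left\{\begin{aligned}
\partial_t^2u-\Delta u&=u^5, && x\in\Omega\\
u&=0, && x\in\partial\Omega.
\end{aligned}\right.
\end{equation}
Put $\vec u=(u,\partial_tu)$, $\partial u=(\partial_tu,\nabla u)$, $\HHH=\dot H^1_0(\Omega)\times L^2(\Omega)$ and $S(I)=L^5(I,L^{10})$. Functions on $\Omega$ are extended by $0$ to $\R^3$. By the Strichartz estimates of \cite{BLP,BSS}, each $\vec u(0)\in\HHH$ generates a unique maximal solution with $\vec u\in C([0,T_+),\HHH)$ and $u\in S([0,T])$ for all $T<T_+$. Its energy
$$E=\int \tfrac12|\partial u|^2-\tfrac16u^6$$
is conserved.

Let $Q\in\dot H^1(\R^3)\setminus\{0\}$ solve $-\Delta Q=Q^5$, and let $\ell\in\R^3$ with $|\ell|<1$. Set $Q_\ell(x)=Q\big(x_\perp+x_\parallel/\sqrt{1-|\ell|^2}\big)$, where $x_\parallel$ is the component of $x$ along $\ell$. Then $Q_\ell(x-\ell t)$ solves the equation on $\R^3$. We call the pair $\vec Q_\ell=(Q_\ell,-\ell\cdot\nabla Q_\ell)$ a \emph{soliton}. The set of solitons is invariant under the maps
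$$(f_0,f_1)\mapsto (f_0,f_1)[\lambda,c]=\Big(\lambda^{-1/2}f_0\big(\tfrac{\cdot-c}{\lambda}\big),\lambda^{-3/2}f_1\big(\tfrac{\cdot-c}{\lambda}\big)\Big).$$

\begin{definition}
\label{D:sum}
A sequence $(\vec g_n)_n$ is a \emph{sum of solitons} if, for some $J\ge0$,
\begin{equation}
\label{sum}
\vec g_n=\sum_{j=1}^J\vec Q^j_{\ell_j}[\lambda^j_n,x^j_n]+o(1)\quad\text{in }(\dot H^1\times L^2)(\R^3),
\end{equation}
where the $\vec Q^j_{\ell_j}$ are solitons and
\begin{equation}
\label{ortho}
j\ne k\Longrightarrow \frac{\lambda^j_n}{\lambda^k_n}+\frac{\lambda^k_n}{\lambda^j_n}+\frac{|x^j_n-x^k_n|}{\lambda^j_n}\to\infty.
\end{equation}
\end{definition}

The reference result on the Euclidean space is due to Duyckaerts, Jia, Kenig and Merle \cite{DJKM}.

\begin{exttheo}
\label{T:DJKM}
Let $\Omega=\R^3$ and assume $\sup_{t<T_+}\|\vec u(t)\|_\HHH<\infty$. There is a sequence $t_n\to T_+$ such that $\vec u(t_n)-\vec v(t_n)$ is a sum of solitons. Here $v$ is a free wave if $T_+=\infty$, and $\vec v$ is a fixed element of $\HHH$ if $T_+<\infty$.
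\end{exttheo}

For radial solutions on the Euclidean space, the decomposition holds for all times: see \cite{DKM13} in dimension $3$ and \cite{JL} in higher dimensions. Without symmetry, the profiles $Q^j$ can depend on the sequence of times \cite{CHS}.

Much less is known when $K\neq\emptyset$. Duyckaerts and Yang proved that, for superquintic powers, global radial solutions outside a ball approach a stationary solution plus a linear wave \cite{DY1}. They then constructed the corresponding center-stable manifolds \cite{DY2}, a problem which motivated their linear estimates in exterior domains \cite{DY3}. For the defocusing equation, solutions are global on every smooth domain \cite{BLP}, and scatter outside star-shaped obstacles \cite{BSS} and outside certain pairs of convex obstacles \cite{LL}. We do not know of any earlier resolution result for large nonradial solutions of \eqref{NLW} in the presence of a boundary. We prove two such results.

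For global solutions we use the geometric condition of Morawetz \cite{Mo}.

\begin{assumption}
\label{As:star}
$K$ is compact, and $x\cdot\nu(x)\ge0$ for all $x\in\partial\Omega$.
\end{assumption}

We measure the distance from $\vec g$ to the decoupled multi-solitons by
$$\dd(\vec g)=\inf\Big\{\Big\|\vec g-\sum_{j=1}^J\vec Q^j_{\ell_j}\Big\|_{\dot H^1\times L^2}+\sum_{j\ne k}\int|\nabla Q^j_{\ell_j}|\,|\nabla Q^k_{\ell_k}|\Big\},$$
where the infimum runs over all finite, possibly empty, families of solitons. The \emph{upper density} of a set $A\subset[0,T_+)$ is $\limsup_{T\to\infty}|A\cap[0,T]|/T$ if $T_+=\infty$, and $\limsup_{s\to0}|A\cap[T_+-s,T_+)|/s$ if $T_+<\infty$.

\begin{theorem}
\label{T:global}
Let $K$ satisfy Assumption \ref{As:star}, and let $u$ be any solution of \eqref{NLW} with $T_+=\infty$. There is a finite energy solution $v_L$ of the free wave equation on $\R^3$ such that
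\begin{equation}
\label{dG}
\dd\big(\vec u(t)-\vec v_L(t)\big)\to0
\end{equation}
as $t\to\infty$ outside a set of density zero.

Moreover, for every $\delta>0$ there is a set $G_\delta$, whose complement has upper density at most $\delta$, with the following property. Every sequence $t_n\to\infty$ in $G_\delta$ has a subsequence along which $\vec u(t_n)-\vec v_L(t_n)$ is a sum of solitons. For each $j$, one has $\lambda^j_n/t_n\to0$ and $x^j_n/t_n\to\ell_j$, and either $\lambda^j_n\to\infty$ or $\dist(x^j_n,K)/\lambda^j_n\to\infty$.
\end{theorem}

For blow-up solutions no geometric assumption is needed: $\Omega$ may be bounded, or may be the exterior of a trapping obstacle.

\begin{theorem}
\label{T:blowup}
Let $u$ be a solution of \eqref{NLW} such that $T_+<\infty$ and $\sup_{t<T_+}\|\vec u(t)\|_\HHH<\infty$. Then $\vec u(t)$ has a weak limit $\vec v_0\in\HHH$ as $t\to T_+$, and
\begin{equation}
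\label{dB}
\dd\big(\vec u(t)-\vec v_0\big)\to0
\end{equation}
as $t\to T_+$ outside a set of density zero.

Moreover, there are a finite set $\SSS\subset\overline\Omega$ and, for every $\delta>0$, a set $G_\delta$ whose complement has upper density at most $\delta$, with the following property. Every sequence $t_n\to T_+$ in $G_\delta$ has a subsequence along which $\vec u(t_n)-\vec v_0$ is a sum of solitons. For each $j$ there is $x^j\in\SSS$ such that
$$\frac{\lambda^j_n}{T_+-t_n}\to0,\qquad\frac{x^j-x^j_n}{T_+-t_n}\to\ell_j,\qquad\frac{\dist(x^j_n,K)}{\lambda^j_n}\to\infty.$$
\end{theorem}

\begin{remark}
Apart from the boundary, these statements differ from Theorem \ref{T:DJKM} in two ways. The decomposition holds for most times rather than along one sequence, and global solutions are not assumed to be bounded. Our proof does not use Theorem \ref{T:DJKM}, nor the construction of the radiation term in \cite{DKM19}.
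\end{remark}

Both theorems come from the following estimate and from its analog at a blow-up point.

\begin{theorem}
\label{T:kinetic}
Under the assumptions of Theorem \ref{T:global},
$$\lim_{T\to\infty}\frac1T\int_T^{2T}\!\!\int_{|x|\le2t}\Big|\partial_tu+\frac xt\cdot\nabla u\Big|^2dx\,dt=0.$$
\end{theorem}

We keep the general scheme of \cite{DJKM}: a Morawetz identity shows that profiles are solitons, and a virial identity, used as in \cite{JK}, confines the remainder to the light cone. We write the Morawetz identity with a shifted vertex, as Sterbenz and Tataru do for wave maps \cite{ST}. The boundary terms at a blow-up point are estimated as in \cite{BLP}, and the exclusion of self-similar limits is a variant of an argument of Kenig and Merle \cite{KM}. Three further ingredients are needed.

The first concerns the light cone. In \cite{DJKM}, the energy near the cone is removed by a channel of energy argument, which follows it in a thin shell along the cone. This does not apply at a boundary point, since gliding rays lag behind the cone and leave the shell. We show instead that $u$ obeys Strichartz bounds in a fixed sector around the cone, on each dyadic time interval. This uses null components of the conservation laws, an idea related to \cite{DKM19}. We then prove that a corrected energy pairing between $u$ and an outgoing linear wave is almost conserved across all dyadic intervals.

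The second gives the statement on densities. The Morawetz functional is only asymptotically monotone. However, its critical values are sums of energies of stationary solutions, and these form a countable set. This forces the functional to converge. The underlying principle is familiar in dynamical systems, see e.g. \cite{Be}.

The third replaces the a priori bound. We show that the squared energy norm of a global solution is uniformly integrable on dyadic time intervals.

We do not obtain convergence for all times in \eqref{dG} and \eqref{dB}. We also leave open the case of global solutions outside a general non-trapping obstacle, where stationary solutions on $\Omega$ would have to be allowed in the decomposition. Assumption \ref{As:star} is used twice: for the sign of the boundary term in \eqref{Mprime}, and in Lemma \ref{L:Liouville}.

Section \ref{S:prelim} reduces both theorems to a problem in a cone. Section \ref{S:cone} studies the solution near the boundary of this cone, and Section \ref{S:Morawetz} contains the monotonicity formula. The theorems are proved in Section \ref{S:resolution}. Appendices \ref{A:singular} and \ref{A:stationary} deal with the singular set and with stationary solutions.

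\section{Reduction to a problem in a cone}
\label{S:prelim}

Constants may depend on $\Omega$ and $u$. A \emph{Dirichlet wave} is a finite energy solution of $\partial_t^2w=\Delta w$ on $\Omega$ that vanishes on $\partial\Omega$. A \emph{free wave} is a finite energy solution on $\R^3$.

\subsection{Small data theory}
Let $\partial_t^2w-\Delta w=F$ with Dirichlet conditions, on an interval $I\ni t_0$ with $|I|\le1$. By \cite{BSS} and finite speed of propagation,
\begin{equation}
\label{Strichartz}
\|\partial w\|_{L^\infty(I,L^2)}+\|w\|_{L^4(I,L^{12})}\lesssim\|\partial w(t_0)\|_{L^2}+\|F\|_{L^1(I,L^2)}.
\end{equation}
On $\R^3$ the same holds for every interval. By H\"older's inequality,
\begin{equation}
\label{interp}
\|w\|_{S(I)}\le\|w\|_{L^4(I,L^{12})}^{4/5}\|w\|_{L^\infty(I,L^6)}^{1/5}.
\end{equation}

\begin{lemma}
\label{L:small}
There is $\delta_0>0$ with the following property. Let $u$ solve \eqref{NLW} on $I=[t_0,t_1]$, let $O\subset\R^3$ be open, and let $\Gamma=\{(t,x)\in I\times\R^3:\dist(x,\R^3\setminus O)>t-t_0\}$. Suppose either that $w$ is a Dirichlet wave and $|I|\le1$, or that $w$ is a free wave and $O\subset\Omega$. If $\vec w(t_0)=\vec u(t_0)$ on $O$ and $\|w\|_{S(I)}\le\delta_0$, then $\|\indic_\Gamma u\|_{S(I)}\le2\|w\|_{S(I)}$ and
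$$\|\indic_\Gamma\partial(u-w)\|_{L^\infty L^2}+\|\indic_\Gamma(u-w)\|_{L^\infty L^6}\lesssim\|w\|_{S(I)}^5.$$
\end{lemma}

\begin{proof}
On $\Gamma$, the function $u-w$ equals the solution of the linear equation with zero data and source $\indic_\Gamma u^5$. Apply \eqref{Strichartz}, \eqref{interp} and a continuity argument in $t_1$.
\end{proof}

\subsection{Conservation laws}
Let
$$e=\tfrac12|\partial u|^2-\tfrac16u^6,\qquad p=-u_t\nabla u,\qquad\Theta_{ij}=\partial_iu\,\partial_ju+\delta_{ij}(u_t^2-e).$$
These densities are bounded by a multiple of $\mu[u]:=|\partial u|^2+u^6$. Let $a$, $b$ be Lipschitz functions and $Z$ a Lipschitz vector field, with bounded support in $x$. Then
\begin{align}
\label{idE}
\frac d{dt}\int ae&=\int a_te+\nabla a\cdot p,\\
\label{idP}
\frac d{dt}\int Z\cdot p&=\int\big(Z_t\cdot p+\partial_jZ_i\,\Theta_{ij}\big)+\frac12\int_{\partial\Omega}(Z\cdot\nu)|\partial_\nu u|^2,\\
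\label{idL}
\frac d{dt}\int b\,uu_t&=\int b_tuu_t-u\nabla b\cdot\nabla u+b\big(u_t^2-|\nabla u|^2+u^6\big).
\end{align}
These standard identities hold for our solutions by approximation, since $u^5\in L^1_{\rm loc}L^2$. They hold for linear waves once the terms $u^6$ are removed.

\subsection{The two cases}
We treat two situations together.

\emph{Case {\rm(G)}.} The solution $u$ is as in Theorem \ref{T:global}. We set $t_*=\infty$ and $\kappa=0$. A \emph{linear wave} means a free wave.

\emph{Case {\rm(B)}.} The solution $u$ is as in Theorem \ref{T:blowup}, and we fix a point of the set $\SSS$ given by Proposition \ref{P:singular}. We move this point to the origin and replace $t$ by $T_+-t$, so that the singularity is at $t=0$. We set $t_*=0$ and $\kappa=1$. A \emph{linear wave} means a Dirichlet wave. Whether or not $0\in\partial\Omega$,
\begin{equation}
\label{flat}
|x\cdot\nu|\lesssim|x|^2\quad\text{on }\partial\Omega.
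\end{equation}

In both cases we study the rescaled solutions $u_T(t,x)=T^{1/2}u(Tt,Tx)$ on $\Omega_T=T^{-1}\Omega$, for $T$ close to $t_*$. We put $h_T(t)=\|\partial u_T(t)\|_{L^2}^2$, so that
\begin{equation}
\label{L6}
\|u_T(t)\|_{L^6}^6=3h_T(t)-6E.
\end{equation}
The symbol $o(1)$ denotes a quantity that tends to $0$ as $T\to t_*$, all other parameters being fixed.

\begin{proposition}
\label{P:basic}
Let $0<t_1<t_2$ and $c,R>0$.
\begin{enumerate}
\item[(i)] We have $\sup_{t_1\le t\le t_2}\int_{t+c<|x|<R}\mu[u_T]\,dx=o(1)$. In case {\rm(G)} one may take $R=\infty$.
\item[(ii)] For $T$ close to $t_*$, the functions $h_T$ are bounded and uniformly integrable in $L^1(t_1,t_2)$.
\item[(iii)] In case {\rm(B)}, $\int_{t_1}^{t_2}\int_{\partial\Omega_T\cap\{|x|<R\}}|x\cdot\nu|\,|\partial_\nu u_T|^2=o(1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1. Case {\rm(B)}.} Statement (i) follows from Proposition \ref{P:singular}, and (ii) holds because $h_T$ is bounded. Let $\tilde\nu\in C_0^\infty(\R^3)$ extend $\nu$. Apply \eqref{idP} to $u_T$, with $Z$ equal to $\tilde\nu(Tx)$ times a fixed nonnegative cutoff. This shows that $\partial_\nu u_T$ is locally bounded in $L^2$. By \eqref{flat}, $|x\cdot\nu|\lesssim T$ on bounded parts of $\partial\Omega_T$, and (iii) follows.

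\smallskip\noindent
\emph{Step 2. Case {\rm(G)}: the exterior region and the averaged bound.} The truncation of $\vec u(0)$ to $\{|x|>A\}$ by a smooth cutoff tends to $0$ in $\HHH$ as $A\to\infty$. By Lemma \ref{L:small}, $\sup_t\int_{|x|>t+A}\mu[u]\,dx\to0$ as $A\to\infty$. This gives (i).

We next use the test function method \cite{MP}. Let $\theta$ be the cube of a nonnegative function in $C_0^\infty((0,\infty))$, so that $|\theta''|\lesssim\theta^{1/3}$. Let $\zeta\in C_0^\infty(\R^3)$ equal $1$ on a large ball. By \eqref{L6},
\begin{equation}
\label{lagr}
\int\big((\partial_tu_T)^2-|\nabla u_T|^2+u_T^6\big)dx\ge2h_T-6E.
\end{equation}
Integrating \eqref{idL} with $b=\theta\zeta$ and using (i), we obtain
$$\int\theta\,(2h_T-6E)\,dt\le\frac12\iint u_T^2\,(\theta''\zeta-\theta\Delta\zeta)+o(1)\lesssim1+\int(\theta h_T)^{1/3}dt.$$
Hence $\int\theta h_T$ is bounded.

\smallskip\noindent
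\emph{Step 3. Case {\rm(G)}: uniform integrability.} We drop the index $T$. Let $\Lambda\ge1+|E|$. Let $(s_0,s_1)$ be an interval on which $h>\Lambda$, with $h(s_0)=h(s_1)=\Lambda$. On this interval, by \eqref{L6}, \eqref{lagr} and Young's inequality,
$$\frac d{dt}\int u_t\,(u-u(s_0))\,dx\ge2h-6E-h^{1/2}\Lambda^{1/2}-Ch^{5/6}\Lambda^{1/6}\ge h-C\Lambda.$$
The differentiated quantity vanishes at $s_0$. At $s_1$ it is at most $\Lambda^{1/2}\int_{s_0}^{s_1}h^{1/2}\le\frac12\int_{s_0}^{s_1}(h+\Lambda)$. Therefore $\int_{s_0}^{s_1}h\le C\Lambda(s_1-s_0)$.

By Step 2, there are $t_1'\in[t_1/2,t_1]$ and $t_2'\in[t_2,2t_2]$ at which $h\le\Lambda_0$, where $\Lambda_0\geq 1+|E|$ is independent of $T$. Let $H(\Lambda)=\int_{t_1'}^{t_2'}(h-\Lambda)_+$. Summing over the components of $\{h>\Lambda\}$ gives $H(\Lambda)\le-C\Lambda H'(\Lambda)$ for almost all $\Lambda>\Lambda_0$. Thus $H(\Lambda)\lesssim\Lambda^{-1/C}$ uniformly in $T$, which proves (ii).
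\end{proof}

\section{The solution near the light cone}
\label{S:cone}

We write $r=|x|$, $L=\partial_t+\partial_r$ and $p_r=p\cdot x/r$, and we denote by $\ang$ the angular part of the gradient.

\subsection{Outgoing linear waves}
Let $0\le a\le t_0$. Let $w$ be a linear wave whose data at time $t_0$ are supported in $\{|x|\le t_0+a\}$. For $t\ge t_0$, we set $\tau=t+a$, $y=x/\tau$ and
$$q(t)=\int|w_t+y\cdot\nabla w|^2+|\nabla w|^2-|y\cdot\nabla w|^2+\frac{w^2}{\tau^2}.$$
On the support of $w$ we have $|y|\le1$. Hence $|\nabla w|^2-|y\cdot\nabla w|^2$ dominates both $|\ang w|^2$ and $(1-|y|^2)|\nabla w|^2$.

\begin{lemma}
\label{L:linear}
Assume $\|\partial w\|_{L^2}\le M$. Let $t\ge t_0$, with $4t\le1$ in case {\rm(B)}. Then, with constants depending on $M$,
$$q(t)\lesssim\frac{t_0}tq(t_0)+\kappa t,\qquad\|w(t)\|_{L^6}\lesssim q(t)^{1/3},\qquad\|w\|_{S([t,4t])}\lesssim\sup_{[t,4t]}q^{1/15}.$$
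\end{lemma}

\begin{proof}
Let $D=\int\frac\tau2|\partial w|^2+w_t\,x\cdot\nabla w+ww_t$ and $X=w_t+y\cdot\nabla w$. An integration by parts gives
$$\frac D\tau=\int\frac12X^2+\frac w\tau X+\frac32\frac{w^2}{\tau^2}+\frac12\big(|\nabla w|^2-|y\cdot\nabla w|^2\big),$$
which is comparable to $q$. By \eqref{idE}--\eqref{idL}, $D$ is constant in case (G). In case (B), $D'=-\frac12\int_{\partial\Omega}(x\cdot\nu)|\partial_\nu w|^2$. Identity \eqref{idP} with $Z=\tilde\nu$ bounds $\partial_\nu w$ in $L^2((t_0,1)\times\partial\Omega)$, so $D(t)\le D(t_0)+Ct^2$ by \eqref{flat}. This proves the first bound.

Note that $q\lesssim M^2$. On $\{|y|\le1/2\}$, the Sobolev inequality bounds the $L^6$ norm of $w$ by $Cq^{1/2}$. On the remaining region we use a partition of unity, polar coordinates, and the inequality $\|f\|_{L^6}\lesssim\prod_{i=1}^3\|\partial_if\|_{L^2}^{1/3}$. Two of the three derivatives are angular, hence $O(q^{1/2})$ in $L^2$. This proves the second bound. The third follows from \eqref{Strichartz} and \eqref{interp}.
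\end{proof}

\subsection{Strichartz bounds in a sector}
Fix a nonnegative $\theta\in C_0^\infty((0,\infty))$. From now on $\eps>0$ is small, and implicit constants are independent of $\eps$ and $T$. In this subsection, $e$, $p$ and $\Theta$ are computed from $u_T$.

We first record two inequalities. Cut off $u_T$ between $r=t+\eps$ and $r=t+2\eps$, and apply Hardy's inequality in the ball of radius $t+2\eps$. By Proposition \ref{P:basic},
\begin{equation}
\label{Hardy}
\iint_{r\le t+\eps}\theta(t)\,\frac{u_T^2}{(t+2\eps-r)^2}\lesssim1+o(1).
\end{equation}
Next, let $k(t,r)$ be Lipschitz and supported in a fixed compact subset of $\{t>0\}$, and let $a=\int_r^\infty k\,dr'$. Then \eqref{idE} gives $\iint k(e-p_r)=-\iint(La)\,e$. Since $La=\int_r^\infty Lk\,dr'$,
\begin{equation}
\label{signed}
\Big|\iint k\,(e-p_r)\Big|\lesssim\sup_t\int_0^\infty|Lk|\,dr.
\end{equation}

Let $\beta\in C_0^\infty((-3,3))$ satisfy $0\le\beta\le1$ and $\beta=1$ on $[-2,2]$.

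\begin{lemma}
\label{L:gap}
Let $k=\theta(t)\beta\big(\frac{r-t}\eps\big)$. Then
$$\iint k|Lu_T|^2\lesssim\eps+o(1),\qquad\iint k|\ang u_T|^2\lesssim\eps+\Big(\iint k|Lu_T|^2\Big)^{1/2}+o(1).$$
\end{lemma}

\begin{proof}
Let $a=\theta(t)\zeta(r)\int_{-\infty}^{(r-t)/\eps}\beta$, where $\zeta$ is a fixed cutoff equal to $1$ on a large ball. Then $a$, $La$ and $a_r-k/\eps$ are $O(1)$, and $r\gtrsim1$ on the support of $a$. Subtract \eqref{idP} with $Z=ax/r$ from \eqref{idE}, and integrate in time. The boundary term vanishes for large $T$ in case (G), and is $o(1)$ in case (B). Since $e-2p_r+\Theta_{rr}=|Lu_T|^2$, we obtain
$$\iint a_r|Lu_T|^2=\iint(La)(e-p_r)-\frac ar(\operatorname{tr}\Theta-\Theta_{rr})+o(1).$$
The integral on the right is bounded, and the first inequality follows.

Since $Lk=\theta'\beta(\frac{r-t}\eps)$, inequality \eqref{signed} gives
\begin{equation}
\label{gap1}
\iint k\big(|Lu_T|^2+|\ang u_T|^2-\tfrac13u_T^6\big)=2\iint k(e-p_r)=O(\eps).
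\end{equation}
Moreover $(\partial_t^2-\Delta)k=(\partial_t-\partial_r)Lk-\frac2rk_r=O(1/\eps)$. We may apply \eqref{Hardy} with $3\eps$ in place of $\eps$ and with a larger $\theta$. Together with \eqref{idL}, this yields
\begin{multline}
\label{gap2}
\iint k\big(Lu_T\,(\partial_t-\partial_r)u_T-|\ang u_T|^2+u_T^6\big)\\
=\frac12\iint u_T^2\,(\partial_t^2-\Delta)k=O(\eps)+o(1).
\end{multline}
Add three times \eqref{gap1} to \eqref{gap2}. The terms $u_T^6$ cancel, and the Cauchy--Schwarz inequality gives the second bound.
\end{proof}

\begin{proposition}
\label{P:sector}
There is $\eta\in(0,1/2)$ such that, with $\Sigma=\{(1-\eta)t\le|x|\le3t\}$,
$$\|\indic_\Sigma u\|_{S([T,2T])}+\sup_{T\le t\le2T}\int\indic_\Sigma\,\mu[u]\,dx\lesssim1$$
for all $T$ close to $t_*$.
\end{proposition}

\begin{proof}
Let $T$ be close to $t_*$, depending on $\eps$. By Lemma \ref{L:gap}, \eqref{Hardy} and Chebyshev's inequality, there is a time $t_0\in[1,2]$ at which
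$$\int_{|r-t_0|\le2\eps}|\partial u_T|^2+\eps^{-2}u_T^2\lesssim1,\qquad\int_{|r-t_0|\le2\eps}|Lu_T|^2+|\ang u_T|^2\lesssim\sqrt\eps.$$
Let $\chi_1=\beta(2(r-t)/\eps)$. Choose $\chi_2$ supported in $\{t+\eps\le r\le21\}$ such that $\chi_1+\chi_2=1$ on $\{t-\eps<r<20\}$. For $i=1,2$, let $w_i$ be the linear wave, in the rescaled variables, that has the same Cauchy data as $\chi_iu_T$ at time $t_0$.

By Proposition \ref{P:basic}(i), $\|\partial w_2\|_{L^2}=o(1)$. For $w_1$ we use Lemma \ref{L:linear} with $a=2\eps$. We have $\|\partial w_1\|_{L^2}\lesssim1$. Since $L\chi_1=0$, and $1-|y|\lesssim\eps$ on the support of $\chi_1$, we also have $q(t_0)\lesssim\sqrt\eps$. Hence
$$\|w_1+w_2\|_{S([t_0,4])}\lesssim(\sqrt\eps+\kappa T)^{1/15}+o(1).$$
Fix $\eps$ so small that this norm is eventually less than $\delta_0$. Lemma \ref{L:small} with $O=\{t_0-\eps<r<20\}$ then bounds $u_T$ on $\{2\le t\le4,\ t-\eps<r<17\}$. The proposition follows with $\eta=\eps/5$.
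\end{proof}

\subsection{The radiation term}
Fix $\chi\in C_0^\infty(\R^3)$ supported in $\{1-\eta/2\le|y|\le3\}$ and equal to $1$ on $\{1-\eta/4\le|y|\le2\}$.

\begin{definition}
\label{D:outgoing}
A sequence $t_n\to t_*$ is \emph{outgoing} if there are $a_n=o(t_n)$ and linear waves $w_n$ with bounded energy such that:
\begin{itemize}
\item $\vec w_n(t_n)$ is supported in $\{|x|\le t_n+a_n\}$;
\item the corresponding quantity $q_n(t_n)$ tends to $0$;
\item $\|\partial w_n(t_n)-\chi(x/t_n)\,\partial u(t_n)\|_{L^2}\to0$.
\end{itemize}
\end{definition}

\begin{proposition}
\label{P:radiation}
Let $(t_n)_n$ be outgoing. In case {\rm(B)}, $\|\partial w_n\|_{L^2}\to0$. In case {\rm(G)}, $w_n$ converges in energy norm to a free wave $v_L$, which does not depend on the outgoing sequence.
\end{proposition}

\begin{proof}
\emph{Step 1. An almost conserved pairing.} Write $\chi$ for $\chi(x/t)$. For $t\ge t_n$, with $t$ small in case (B), let
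$$\PPP_n(t)=\int\chi\,\big(\partial u\cdot\partial w_n-u^5w_n\big)dx.$$
By the equations for $u$ and $w_n$,
\begin{multline*}
\PPP_n'=-5\int\chi\,u^4u_tw_n+\int\partial_t\chi\,\big(\partial u\cdot\partial w_n-u^5w_n\big)\\
-\int\nabla\chi\cdot\big(u_t\nabla w_n+\partial_tw_n\nabla u\big).
\end{multline*}
There is no boundary term: in case (G), $\chi$ vanishes near $K$, and in case (B), both functions satisfy the Dirichlet condition.

We integrate over $[T,2T]$, where $T\ge t_n$, and use Proposition \ref{P:sector}. The first term contributes at most
$$C\|\indic_\Sigma u\|_{S([T,2T])}^4\,\|\indic_\Sigma u_t\|_{L^\infty([T,2T],L^2)}\,\|w_n\|_{S([T,2T])}\lesssim\|w_n\|_{S([T,2T])}.$$
The derivatives of $\chi$ are $O(1/t)$. They meet the support of $w_n$ only in $\{|x|\le(1-\eta/4)t\}$, where the $L^2$ norm of $\partial w_n$ is $O(q_n^{1/2})$. By Lemma \ref{L:linear},
$$\int_T^{2T}|\PPP_n'|\,dt\lesssim\Big(\frac{t_n}Tq_n(t_n)+\kappa T\Big)^{1/15}.$$
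Also $\PPP_n(t_n)=\|\partial w_n\|_{L^2}^2+o(1)$. Summing over $T=2^kt_n$, we obtain, uniformly in $t\ge t_n$,
\begin{equation}
\label{pairing}
\big|\PPP_n(t)-\|\partial w_n\|_{L^2}^2\big|\lesssim\kappa t^{1/15}+o(1).
\end{equation}

\smallskip\noindent
\emph{Step 2. Case {\rm(B)}.} The supports of $\vec w_n(t_n)$ shrink to a point, so $\vec w_n(t)\rightharpoonup0$ in $\HHH$ for each fixed $t$. Hence $\PPP_n(t)\to0$. By \eqref{pairing}, $\limsup\|\partial w_n\|_{L^2}^2\lesssim t^{1/15}$, and we let $t\to0$.

\smallskip\noindent
\emph{Step 3. Case {\rm(G)}.} Let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ be the conserved energy product and norm of free waves. If $t_m\ge t_n$, then \eqref{pairing} at $t=t_m$ gives $\langle w_m,w_n\rangle=\|w_n\|^2+o(1)$ as $m,n\to\infty$. Therefore
$$\|w_m-w_n\|^2=\|w_m\|^2-\|w_n\|^2+o(1).$$
It follows that $\liminf\|w_m\|\ge\limsup\|w_n\|$. The norms thus converge, and the same formula shows that $(w_n)_n$ is a Cauchy sequence. Two outgoing sequences can be interlaced into a single one, so the limit is always the same.
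\end{proof}

\section{An asymptotic monotonicity formula}
\label{S:Morawetz}

Let $\zeta_0\in C^\infty(\R,[0,1])$ equal $1$ on $(-\infty,1/2]$ and $0$ on $[1,\infty)$. For small $\eps\in2^\Z$, put $\tau=t+2\eps$ and $\rho=\sqrt{\tau^2-r^2}$. With $e$ and $p$ computed from $u_T$, define
\begin{align*}
\MMM^T_\eps(t)&=\int\zeta_0\Big(\frac{r-t}\eps\Big)\Big(\frac{\tau e-x\cdot p+\frac12u_T\partial_tu_T}\rho-\frac{\tau u_T^2}{4\rho^3}\Big)dx,\\
\DDD(T)&=\int_1^3\!\int_{|x|\le5}\big|t\partial_tu_T+x\cdot\nabla u_T+\tfrac12u_T\big|^2dx\,dt.
\end{align*}

\begin{proposition}
\label{P:Morawetz}
There are $c,C>0$ and a function $m(T)$, bounded as $T\to t_*$, such that
\begin{equation}
\label{Lyap}
m(T)-m(4T)\ge c\,\DDD(T)-o(1)
\end{equation}
and, for each small $\eps\in2^\Z$, uniformly in $t\in[1,3]$,
\begin{equation}
\label{sandwich}
m(4T)-C\sqrt\eps-o(1)\le\MMM^T_\eps(t)\le m(T)+C\sqrt\eps+o(1).
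\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1. The identity.} Write $u$ for $u_T$ and let $Y=\tau\partial_t+x\cdot\nabla$. Derivatives of the cutoff $\zeta_0$ are supported in $\{r\ge t+\eps/2\}$. By Proposition \ref{P:basic}(i) they contribute $o(1)$, locally uniformly in $t$, and we omit them.

Add \eqref{idE} with $a=\tau/\rho$ and \eqref{idP} with $Z=-x/\rho$. The interior integrand is
$$\frac{e-\operatorname{tr}\Theta}\rho-\frac{\tau^2e-2\tau\,x\cdot p+\Theta_{ij}x_ix_j}{\rho^3}=-\frac{u_t^2-|\nabla u|^2+u^6}{2\rho}-\frac{(Yu)^2}{\rho^3}.$$
Adding \eqref{idL} with $b=1/(2\rho)$ turns this into $-\big((Yu)^2+\frac12uYu\big)/\rho^3$. Finally,
$$\partial_t\Big(\frac{\tau u^2}{4\rho^3}\Big)+\operatorname{div}\Big(\frac{xu^2}{4\rho^3}\Big)=\frac{\frac12uYu+\frac14u^2}{\rho^3}.$$
Altogether,
\begin{equation}
\label{Mprime}
\frac d{dt}\MMM^T_\eps=-\int\zeta_0\frac{(Yu+\frac12u)^2}{\rho^3}-\frac12\int_{\partial\Omega_T}\zeta_0\frac{x\cdot\nu}\rho|\partial_\nu u|^2+o(1).
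\end{equation}
In case (G), the boundary contribution is nonpositive by Assumption \ref{As:star}. In case (B), it is $o(1)$ in $L^1_{\rm loc}(dt)$ by Proposition \ref{P:basic}(iii). Thus $\MMM^T_\eps$ is nonincreasing on $[3/4,4]$, up to $o(1)$. Since $\rho\lesssim1$ and $\tau-t=2\eps$, we also get
\begin{equation}
\label{drop}
\MMM^T_\eps(1)-\MMM^T_\eps(3)\ge c\,\DDD(T)-C\eps^2-o(1).
\end{equation}

\smallskip\noindent
\emph{Step 2. Removal of the parameter $\eps$.} Fix a nonnegative $\theta\in C_0^\infty((3/4,1))$ with integral $1$, and let $m_\eps(T)=\int\theta\,\MMM^T_\eps\,dt$. For fixed $\eps$, this is bounded as $T\to t_*$. We claim that
\begin{equation}
\label{Cauchy}
|m_\eps(T)-m_{\eps/2}(T)|\lesssim\sqrt\eps+o(1).
\end{equation}
Let $\sigma=\tau-r$, so that $\eps\le\sigma\lesssim1$ on the domain of integration. Write $\tau e-x\cdot p=\sigma e+r(e-p_r)$. In $\MMM^T_\eps$, the densities
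$$e,\qquad e-p_r,\qquad uu_t,\qquad u^2$$
carry the weights $\sigma^{1/2}$, $\sigma^{-1/2}$, $\sigma^{-1/2}$ and $\sigma^{-3/2}$, multiplied by the cutoff and by smooth functions of $(t,r,\eps)$. When $\eps$ is replaced by $\eps/2$, these weights change by
$$O(\eps\sigma^{-1/2}),\qquad O(\eps\sigma^{-3/2}),\qquad O(\eps\sigma^{-3/2}),\qquad O(\eps\sigma^{-5/2}).$$
This includes the region where the two cutoffs differ, since $\sigma\approx\eps$ there.

The first change is $O(\sqrt\eps)$. For the second we use \eqref{signed}: since $L(t-r)=0$, its derivative along $L$ is again $O(\eps\sigma^{-3/2})$, and $\int\eps\sigma^{-3/2}dr\lesssim\sqrt\eps$. The last two changes are $O(\sqrt\eps/\sigma)$ and $O(\sqrt\eps/\sigma^2)$, and we use \eqref{Hardy}. This proves \eqref{Cauchy}.

Summing a geometric series, we get $\limsup_{T\to t_*}|m_\eps-m_{\eps'}|\lesssim\sqrt\eps$ for $\eps'<\eps$. Let $m(T)=m_{\eps(T)}(T)$, where $\eps(T)\to0$ slowly enough. Then, for each $\eps$,
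\begin{equation}
\label{mclose}
|m(T)-m_\eps(T)|\lesssim\sqrt\eps+o(1).
\end{equation}

\smallskip\noindent
\emph{Step 3. Conclusion.} By scaling, $\MMM^T_\eps(4t)=\MMM^{4T}_{\eps/4}(t)$. So $m_\eps(T)$ and $m_{\eps/4}(4T)$ are averages of $\MMM^T_\eps$ over $(3/4,1)$ and $(3,4)$ respectively. Step 1 and \eqref{mclose} now give \eqref{sandwich}. Combining \eqref{sandwich} with \eqref{drop}, and using that $\eps$ is arbitrary, we obtain \eqref{Lyap}.
\end{proof}

\section{Resolution into solitons}
\label{S:resolution}

\subsection{Scales at which the dissipation vanishes}
Let $I=[5/4,5/2]$.

\begin{proposition}
\label{P:resolution}
Let $T_n\to t_*$ satisfy $\DDD(T_n)\to0$, and let $u_n=u_{T_n}$. Then
\begin{equation}
\label{gn}
g_n(t):=\int_{|x|\le5}\Big(\Big|\partial_tu_n+\frac xt\cdot\nabla u_n\Big|^2+u_n^2\Big)dx\longrightarrow0\quad\text{in }L^1(1,3).
\end{equation}
Moreover, for each $\delta>0$ there are sets $A_n\subset I$, with $|I\setminus A_n|\le\delta$ for large $n$, that have the following property. If $s_n\in A_n$, then after extraction the sequence $t_n=s_nT_n$ is outgoing, and
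\begin{equation}
\label{decomp}
\partial u_n(s_n)=\sum_{j=1}^J\big(-\ell_j\cdot\nabla P^j_n,\nabla P^j_n\big)+\chi(x/s_n)\,\partial u_n(s_n)+o(1)
\end{equation}
in $L^2(\{|x|\le5\})$. Here $P^j_n$ is the first component of $\vec Q^j_{\ell_j}[\lambda^j_n,x^j_n]$, the $\vec Q^j_{\ell_j}$ are solitons, and \eqref{ortho} holds. The parameters satisfy $\lambda^j_n\to0$, $x^j_n/s_n\to\ell_j$ and $|\ell_j|\le1-\eta$. The sets $(T_n^{-1}K-x^j_n)/\lambda^j_n$ shrink to a point or leave every compact set.
\end{proposition}

\begin{proof}
\emph{Step 1. The weak limit vanishes.} By Proposition \ref{P:basic}, $u_n$ is bounded in $H^1\cap L^6$ on bounded subsets of $(1,3)\times\R^3$. Let $U$ be a weak limit; the convergence is strong in $L^5$ on such sets. Then $U$ vanishes for $|x|>t$, and $tU_t+x\cdot\nabla U+\frac12U=0$. Hence $U=t^{-1/2}W(x/t)$ with $W\in H^1_0(B)$, where $B$ is the unit ball.

The function $U$ solves the equation in the limit of the domains $\Omega_{T_n}$. This limit is $\R^3$, $\R^3\setminus\{0\}$, or a half-space whose boundary contains $0$. A point is removable, as it has zero capacity. In the last case $U$ vanishes outside the half-space, and we replace it by its odd extension. So we may assume that $U$ solves the equation on $(1,3)\times\R^3$.

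We have $rLu_n=(t\partial_t+x\cdot\nabla+\frac12)u_n+(r-t)\partial_tu_n-\frac12u_n$. Take $\theta$ supported in $(1,3)$ in Lemma \ref{L:gap}. By \eqref{Hardy} and the assumption $\DDD(T_n)\to0$, we get $\iint k|Lu_n|^2\lesssim\eps^2+o(1)$. The second bound of the lemma then gives $\int_{1-\eps<|y|<1}|\ang W|^2\lesssim\eps$. Therefore
\begin{equation}
\label{angW}
\int_B(1-|y|)^{-1/2}|\ang W|^2dy<\infty.
\end{equation}
In hyperbolic polar coordinates, the equation for $U$ says that $V=(1-|y|^2)^{1/4}W$ solves $-\Delta_{\mathbb H^3}V-\frac34V=V^5$ in the Klein model of $\mathbb H^3$. The operator on the left is the conformal Laplacian. Passing to the Poincar\'e model, we find that
$$Q(z)=\Big(\frac2{1+|z|^2}\Big)^{1/2}W\Big(\frac{2z}{1+|z|^2}\Big)$$
solves $-\Delta Q=Q^5$ in $B$. Under the map $y=2z/(1+|z|^2)$ we have $1-|y|\approx(1-|z|)^2$. Thus
$$\int_B|\nabla Q|^2dz\lesssim\int_B(1-|y|)^{1/2}|\partial_rW|^2+(1-|y|)^{-1/2}\big(|\ang W|^2+W^2\big)\,dy,$$
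which is finite by \eqref{angW} and Hardy's inequality. The $L^2$ norm of $Q$ on $\{|z|=R\}$ tends to $0$ as $R\to1$, so $Q\in H^1_0(B)$. By Lemma \ref{L:Liouville}, $Q=0$. Hence $U=0$, and \eqref{gn} follows.

\smallskip\noindent
\emph{Step 2. A first choice of times.} Let $h_n=h_{T_n}$. Let $g_n^*$ and $h_n^*$ be the Hardy--Littlewood maximal functions of $g_n\indic_{(1,3)}$ and $h_n\indic_{(1,3)}$. Let $I'=[9/8,23/8]$. For $\Lambda>0$, define
$$B_n^\Lambda=\big\{t\in I':h_n^*(t)\le\Lambda,\ g_n^*(t)\le\|g_n\|_{L^1}^{1/2}\big\}.$$
Then $|I'\setminus B_n^\Lambda|\lesssim\Lambda^{-1}+o(1)$. By continuity, $h_n\le h_n^*$ and $g_n\le g_n^*$ on $I'$.

Let $s_n\in B_n^\Lambda$, with $s_n\to s$. Let $\zeta$ be a cutoff supported in $\{|x|<5\}$ and equal to $1$ for $|x|\le4$. The sequence $\varphi_n=\zeta u_n(s_n)$ is bounded in $\dot H^1(\R^3)$ and tends to $0$ in $L^2$. We apply G\'erard's theorem \cite{Ge}. After extraction, it gives at most countably many nonzero profiles $P^j$, with parameters satisfying \eqref{ortho}, such that
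$$(\lambda^j_n)^{1/2}\varphi_n(x^j_n+\lambda^j_n\,\cdot)\rightharpoonup P^j,\qquad\sum_j\|\nabla P^j\|_{L^2}^2<\infty.$$
If $P^j_n$ denotes the rescaled profile, $\limsup_n\|\varphi_n-\sum_{j\le J}P^j_n\|_{L^6}$ tends to $0$ as $J$ increases to the number of profiles.

\smallskip\noindent
\emph{Step 3. The profiles are solitons.} Fix $j$ and drop it from the notation. Since $\varphi_n\to0$ in $L^2$, we have $\lambda_n\to0$. By Proposition \ref{P:basic}(i), we may assume $x_n/s_n\to\ell$ with $|\ell|\le1$. Let
$$U_n(t,z)=\lambda_n^{1/2}u_n(s_n+\lambda_nt,x_n+\lambda_nz).$$
The bound on $h_n^*(s_n)$ and \eqref{L6} show that $U_n$ is bounded in $(H^1\cap L^6)_{\rm loc}(\R^4)$. The bound on $g_n^*(s_n)$ shows that $(\partial_t+\ell\cdot\nabla)U_n\to0$ in $L^2_{\rm loc}$. The trace at $t=0$ passes to the weak limit, so $U_n\rightharpoonup P(z-\ell t)$.

If $|\ell|>1-\eta$, Proposition \ref{P:sector} shows that $P(z-\ell t)\in S(\R)$, which forces $P=0$. Hence $|\ell|\le1-\eta$.

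After extraction, the domains $(\Omega_{T_n}-x_n)/\lambda_n$ converge to a set $D$. The function $P(z-\ell t)$ solves the equation on $\R\times D$ and vanishes almost everywhere outside this set. In particular $D\ne\emptyset$. There are three possibilities.
\begin{itemize}
\item $D$ is a half-space. Since $P\neq0$, the vector $\ell$ is tangent to $\partial D$. Then $P=Q_\ell$, where $Q\in\dot H^1_0(D)$ solves $-\Delta Q=Q^5$ in $D$.
\item $D$ is a translated dilate of $\Omega$, with $K\ne\emptyset$. This can only happen in case (G), with $T_nx_n$ bounded. Then $\ell=0$, and $P\in\dot H^1_0(D)$ solves $-\Delta P=P^5$ in $D$.
\item $D$ is $\R^3$, possibly with one point removed.
\end{itemize}
Lemma \ref{L:Liouville} excludes the first two. In the third, $P=Q_\ell$ for a soliton $\vec Q_\ell$, and
\begin{equation}
\label{Nehari}
\int|\nabla P|^2-|\ell\cdot\nabla P|^2-P^6=0.
\end{equation}
By \eqref{Nehari} and the Sobolev inequality, $\|\nabla P\|_{L^2}\gtrsim1$. So the number $J$ of profiles is finite, and $R_n:=\varphi_n-\sum_{j\le J}P^j_n$ tends to $0$ in $L^6$.

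\smallskip\noindent
\emph{Step 4. A second choice of times.} Let
$$\NNN_n(t)=\int\zeta\,\big(|\nabla u_n|^2-(\partial_tu_n)^2-u_n^6\big)dx,\qquad\hat y=\frac x{\max(s_n,|x|)}.$$
Since $g_n(s_n)\to0$, Proposition \ref{P:basic}(i) gives
\begin{equation}
\label{ut}
\partial_tu_n(s_n)=-\hat y\cdot\nabla\varphi_n+o(1)\quad\text{in }L^2(\{|x|\le5\}).
\end{equation}
The profile $P^j_n$ concentrates at a point where $\hat y\to\ell_j$. By \eqref{ortho} and \eqref{Nehari},
\begin{equation}
\label{Nsign}
\NNN_n(s_n)=\int\big(|\nabla R_n|^2-|\hat y\cdot\nabla R_n|^2\big)+o(1).
\end{equation}
The integral is nonnegative. Since the sequence $s_n\in B_n^\Lambda$ was arbitrary, $\liminf_n\inf_{B_n^\Lambda}\NNN_n\ge0$ for every $\Lambda$. By Proposition \ref{P:basic}(ii) and \eqref{L6}, the functions $\NNN_n$ are uniformly integrable. Letting $\Lambda\to\infty$, we see that the negative part of $\NNN_n$ tends to $0$ in $L^1(I')$.

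Let $\theta\ge0$ be smooth, supported in $I'$ and equal to $1$ on $I$. By \eqref{idL} and \eqref{gn}, $\int\theta\NNN_n\,dt\to0$. Therefore $\NNN_n\to0$ in $L^1(I)$. We fix $\Lambda$ large in terms of $\delta$ and define
$$A_n=\big\{t\in I\cap B_n^\Lambda:|\NNN_n(t)|\le\|\NNN_n\|_{L^1(I)}^{1/2}\big\}.$$

\smallskip\noindent
\emph{Step 5. The remainder is outgoing.} Let $s_n\in A_n$. By \eqref{Nsign},
\begin{equation}
\label{Rn}
\int|\ang R_n|^2+(1-|\hat y|^2)|\partial_rR_n|^2\to0.
\end{equation}
Together with Proposition \ref{P:basic}(i), this shows that $\nabla R_n\to0$ in $L^2$ outside every neighborhood of the sphere $\{|x|=s\}$. The profiles concentrate in $\{|x|\le(1-\eta)s\}$. Hence $\nabla R_n=\chi(x/s_n)\nabla u_n(s_n)+o(1)$ in $L^2$, and \eqref{decomp} follows from \eqref{ut}.

Let $w_n$ be the linear wave, in the rescaled variables, with
$$\vec w_n(s_n)=\chi(x/s_n)\,\zeta_0\big((|x|-s_n)/a_n\big)\,\vec u_n(s_n).$$
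We let $a_n\to0$ slowly. Since $u_n(s_n)\to0$ in $L^2_{\rm loc}$, Proposition \ref{P:basic}(i) then gives $\partial w_n(s_n)=\chi(x/s_n)\partial u_n(s_n)+o(1)$ in $L^2$. By \eqref{ut} and \eqref{Rn}, $q_n(s_n)\to0$. Scaling back, we conclude that $(t_n)_n$ is outgoing.
\end{proof}

\subsection{Proof of the main theorems}
Let $\mathcal E$ be the set of all finite sums, including the empty one, of energies $E(Q)$ of solutions $Q\in\dot H^1(\R^3)$ of $-\Delta Q=Q^5$. By Lemma \ref{L:countable}, $\mathcal E$ is countable.

\smallskip\noindent
\emph{Step 1. The critical values.} Suppose that $T_n\to t_*$, and that $m(T_n)$ and $m(4T_n)$ have the same limit $m_*$. We show that $m_*\in\mathcal E$.

By \eqref{Lyap}, $\DDD(T_n)\to0$. Apply Proposition \ref{P:resolution} with $\delta=1/2$, and choose $s_n\in A_n$. After extraction, $s_n\to s$. We evaluate $\MMM^{T_n}_\eps(s_n)$ for fixed $\eps$, with the notation of the preceding proof. The terms in $u_n\partial_tu_n$ and $u_n^2$ tend to $0$, because $g_n(s_n)\to0$.

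The soliton $\vec Q_\ell$ has energy $E(Q)/\sqrt{1-|\ell|^2}$, and its momentum $\int p$ is $\ell$ times its energy. The $j$-th soliton concentrates at $s\ell_j$. Its contribution therefore tends to
$$\frac{s+2\eps-s|\ell_j|^2}{\sqrt{(s+2\eps)^2-s^2|\ell_j|^2}}\;\frac{E(Q^j)}{\sqrt{1-|\ell_j|^2}}=E(Q^j)+O(\eps).$$
The remainder concentrates on $\{|x|=s\}$. By \eqref{ut} and \eqref{Rn}, its densities are $e=|\nabla R_n|^2$ and $p=|\nabla R_n|^2x/|x|$, up to $o(1)$ in $L^1$. On this sphere $(\tau-r)/\rho\lesssim\sqrt\eps$, so its contribution is $O(\sqrt\eps)+o(1)$. The cross terms tend to $0$, by \eqref{ortho} and because the solitons concentrate away from the sphere.

By \eqref{sandwich}, $|m_*-\sum_jE(Q^j)|\lesssim\sqrt\eps$ for all $\eps$. Thus $m_*\in\mathcal E$.

\smallskip\noindent
\emph{Step 2. The dissipation vanishes at all scales.} Let $T\to t_*$ along $4^\Z$ or along $2\cdot4^\Z$. Suppose that $m(T)$ does not converge. Choose $m_*\notin\mathcal E$ strictly between its lower and upper limits. Then there is a sequence $T_n\to t_*$ with
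$$m(T_n)<m_*\le m(4T_n).$$
By \eqref{Lyap}, $m(4T_n)\le m(T_n)+o(1)$, so both sequences tend to $m_*$. This contradicts Step 1. Hence $m$ converges along each of the two sets. By \eqref{Lyap}, $\DDD(T)\to0$ as $T\to t_*$ in $2^\Z$.

Proposition \ref{P:resolution} thus applies to the whole sequence of dyadic scales. The intervals $TI$, $T\in2^\Z$, cover $(0,\infty)$. In case (G), \eqref{gn} now gives Theorem \ref{T:kinetic}.

\smallskip\noindent
\emph{Step 3. End of the proof.} Let $A(T)\subset I$ be the sets given by Proposition \ref{P:resolution}, with $\delta$ replaced by a small multiple of $\delta$. Let $G_\delta$ be the union of the sets $TA(T)$ over dyadic $T$. Its complement has upper density at most $\delta$. Every sequence $t_n\to t_*$ in $G_\delta$ has a subsequence that is outgoing and satisfies \eqref{decomp}.

In case (G), Proposition \ref{P:radiation} gives $\chi(x/t_n)\partial u(t_n)=\partial v_L(t_n)+o(1)$ in $L^2$. By Proposition \ref{P:basic}(i), $\partial u(t_n)\to0$ in $L^2(\{|x|>2t_n\})$. Scaling back \eqref{decomp}, we find that $\vec u(t_n)-\vec v_L(t_n)$ is a sum of solitons, with the parameters described in Theorem \ref{T:global}.

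In case (B), Proposition \ref{P:radiation} gives $\chi(x/t_n)\partial u(t_n)\to0$ in $L^2$. We return to the original time variable, which changes the sign of the velocities. We intersect the sets $G_{\delta/\#\SSS}$ attached to the points of $\SSS$. Outside the balls of radius $2(T_+-t_n)$ centered at these points, $\partial u(t_n)=\partial v(t_n)$, where $v$ is given by Proposition \ref{P:singular}. Moreover $\vec v(t_n)\to\vec v_0$ in $\HHH$, so the energy of $v$ in these balls tends to $0$. Hence $\vec u(t_n)-\vec v_0$ is a sum of solitons, with the parameters described in Theorem \ref{T:blowup}.

Finally, \eqref{ortho} implies $\dd(\vec g_n)\to0$ whenever $(\vec g_n)_n$ is a sum of solitons. So the function in \eqref{dG}, respectively \eqref{dB}, tends to $0$ along each $G_\delta$. For every $\gamma>0$, the set where it exceeds $\gamma$ therefore has density zero. A diagonal argument gives one set of density zero outside which it tends to $0$. \qed

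\appendix

\section{The singular set of a type II blow-up solution}
\label{A:singular}
The next statement is proved in \cite{DKM11} when $\Omega=\R^3$. The same argument works on a domain.

\begin{proposition}
\label{P:singular}
Let $u$ be as in Theorem \ref{T:blowup}. Then $\vec u(t)\rightharpoonup\vec v_0$ in $\HHH$ as $t\to T_+$, for some $\vec v_0$. Let $v$ be the solution of \eqref{NLW} with $\vec v(T_+)=\vec v_0$. There is a finite nonempty set $\SSS\subset\overline\Omega$ such that, for $t$ close to $T_+$, $u(t,x)=v(t,x)$ whenever $\dist(x,\SSS)>T_+-t$.
\end{proposition}

\begin{proof}
Fix a small $\delta_1>0$. Let $\SSS$ be the set of $x\in\overline\Omega$ such that
$$\int_{B(x,4(T_+-t))}\mu[u](t)\ge\delta_1\quad\text{for all }t\in[0,T_+)\text{ with }T_+-t\le1.$$
It is finite, because $\vec u$ is bounded in $\HHH$.

If $x\notin\SSS$, the inequality fails at some time $t$. Cut off $\vec u(t)$ outside $B(x,2(T_+-t))$ and apply Lemma \ref{L:small}. This shows that the $S$ norm of $u$ on $[t,T_+)\times B(x,T_+-t)$ is finite. The same argument applies to the exterior of a large ball.

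Let $\phi$ be smooth, zero near $\SSS$, and constant for large $|x|$. By compactness, $(\partial_t^2-\Delta)(\phi u)\in L^1((0,T_+),L^2)$. So $\phi\vec u(t)$ converges strongly in $\HHH$ as $t\to T_+$. This gives the weak limit $\vec v_0$. It also shows that $\SSS\ne\emptyset$, since $u$ could otherwise be continued. The last assertion follows from uniqueness and finite speed of propagation, applied backward from $T_+$ in cones whose base avoids $\SSS$.
\end{proof}

\section{Stationary solutions}
\label{A:stationary}
The first lemma is the classical Pohozaev argument; see \cite{EL} for the half-space.

\begin{lemma}
\label{L:Liouville}
Let $D$ be a ball, a half-space, or the complement of a nonempty obstacle satisfying Assumption \ref{As:star}. If $Q\in\dot H^1_0(D)$ solves $-\Delta Q=Q^5$ in $D$, then $Q=0$.
\end{lemma}

\begin{proof}
By \cite{BK} and elliptic regularity, $Q$ is smooth up to the boundary. Choose $x_0$ such that $(x-x_0)\cdot\nu$ does not change sign on $\partial D$ and is not identically zero. Multiply the equation by $\zeta(x/R)\big((x-x_0)\cdot\nabla Q+\frac12Q\big)$, where $\zeta$ is a cutoff, and let $R\to\infty$. This gives $\int_{\partial D}((x-x_0)\cdot\nu)\,|\partial_\nu Q|^2=0$. So both Cauchy data of $Q$ vanish on a nonempty open subset of $\partial D$. The potential $Q^4$ is locally bounded and $D$ is connected. By unique continuation, $Q=0$.
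\end{proof}

The second lemma is a case of the Morse--Sard theorem for analytic functionals, see \cite{FNSS}.

\begin{lemma}
\label{L:countable}
The energies of the solutions $Q\in\dot H^1(\R^3)$ of $-\Delta Q=Q^5$ form a countable set.
\end{lemma}

\begin{proof}
The functional $E(f)=\int\frac12|\nabla f|^2-\frac16f^6$ is a continuous polynomial on $\dot H^1(\R^3)$. Let $Q$ be a critical point. Since $Q^4\in L^{3/2}$, the Hessian at $Q$ is the identity plus a compact operator. Lyapunov--Schmidt reduction gives a real analytic function $F$, defined near $0$ in the finite dimensional kernel, whose critical points correspond to those of $E$ near $Q$, with the same critical values. By the \L ojasiewicz inequality, $|F-F(0)|^{1-\gamma}\lesssim|\nabla F|$ near $0$ for some $\gamma\in(0,1)$. So all critical points of $E$ near $Q$ have energy $E(Q)$. Since $\dot H^1(\R^3)$ is separable, countably many such neighborhoods cover the set of critical points.
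\end{proof}

\end{document}
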